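\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ox}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Blocklength-Independent Strong Converse\\ at Zero Quantum Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
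\maketitle

\begin{abstract}
This paper asks how many qubits can be sent through a channel of zero quantum capacity when the channel may be used without limit and a large error is tolerated. The recent strong converse theorems show that $n$ uses carry $o(n)$ qubits. We prove that, after an arbitrarily small amount of white noise is added to any finite-dimensional channel of zero quantum capacity, the fidelity of sending $k$ qubits is at most $C2^{-\theta k}$, with $C$ and $\theta>0$ independent of $n$. Consequently, at every fixed error in $(0,1)$, almost every channel carries either $\Theta(n)$ or $O(1)$ qubits. For the qubit depolarizing channel the bound holds at every noise level above its capacity threshold, and for error probability $p>1/4$ one can take $C=2^{1/4}$ and $\theta=(4p-1)/23$. The added noise cannot be omitted, and when the private capacity vanishes our exponent has the optimal dependence on the noise up to a logarithm. The proof bounds one polynomial in two operator orderings and applies the three-circles theorem.
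\end{abstract}

\section{Introduction}

The quantum capacity of a noisy channel is the best rate at which it can carry qubits with vanishing error. Many familiar channels have capacity zero. This does not say that such a channel carries nothing: a sublinear but unbounded number of qubits might still get through with constant fidelity. In this paper we study when that can happen. We begin with the model and the problem.

\medskip
\noindent\textbf{Channels and codes.}
All Hilbert spaces are finite-dimensional. A channel $\cM$ from $A$ to $B$ and its complement $\cM^c$ are given by an isometry $V:A\to B\ox E$ through
\[
\cM(\rho)=\tr_E V\rho V^*,\qquad \cM^c(\rho)=\tr_B V\rho V^*.
\]
The channel is \emph{antidegradable} if it can be obtained by applying another channel to the output of $\cM^c$. A code of dimension $D$ and blocklength $n$ is a pair of channels, an encoder $\cT$ from $\mathbb C^D$ to $A^{\ox n}$ and a decoder $\cR$ from $B^{\ox n}$ to $\mathbb C^D$. With $\Lambda=\cR\circ\cM^{\ox n}\circ\cT$, its entanglement fidelity is
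\begin{equation}\label{eq:F}
F=\frac1{D^2}\sum_{i,j=1}^D\la i|\Lambda(|i\ra\la j|)|j\ra .
\end{equation}
Let $F(\cM,n,D)$ be the largest fidelity of such a code, and for $\varepsilon\in(0,1)$ let
\[
k_\varepsilon(\cM,n)=\max\{\log_2D: F(\cM,n,D)\ge1-\varepsilon\}.
\]
We write $Q(\cM)$ for the quantum capacity and $P(\cM)\ge Q(\cM)$ for the private capacity. Both vanish for antidegradable channels.

\medskip
\noindent\textbf{The boundedness problem.}
Suppose that $Q(\cM)=0$. \citet{MW} observed that $k_\varepsilon(\cM,n)$ is then bounded in $n$ if $\varepsilon$ is below a universal constant. For antidegradable channels, \citet{KDWW} proved that $k_\varepsilon(\cM,n)\le\log_2[1/(1-2\varepsilon)]$ for $\varepsilon<1/2$. Their no-cloning argument gives nothing once $\varepsilon\ge1/2$. For large errors, even $k_\varepsilon(\cM,n)=o(n)$ was established only in 2026 \citep{Kondra,CT,BT}. This leaves the question of whether
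\begin{equation}\label{eq:question}
\sup_n k_\varepsilon(\cM,n)<\infty\qquad\text{for every }\varepsilon<1.
\end{equation}
Equivalently, does the best fidelity attainable with unlimited use of the channel tend to zero as the message grows? The basic test case is the qubit depolarizing channel
\[
\cD_p(\rho)=(1-p)\rho+\frac p3(\sigma_x\rho\sigma_x+\sigma_y\rho\sigma_y+\sigma_z\rho\sigma_z),\qquad 0\le p<3/4.
\]
To our knowledge, \eqref{eq:question} was known for it only in the entanglement-breaking range $p\ge1/2$.

\subsection{Main Contributions}

First, we prove \eqref{eq:question}, with a fidelity that decays as a power of $D$, for every mixture of a zero-capacity channel with a positive amount of white noise. This answers the question for every channel in the interior of the zero-capacity set, and for all channels outside a set of measure zero. Nothing is assumed about why the capacity vanishes.

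Second, when the private capacity also vanishes, we give an explicit exponent. It depends only on the amount of noise and on the logarithm of the input dimension.

Third, we give lower bounds that delimit these results. Property \eqref{eq:question} fails for some zero-capacity channels, erasure noise cannot replace white noise, and the explicit exponent has the right dependence on the noise up to a logarithm.

\subsection{Related Work}

For channels whose Choi matrix has positive partial transpose, $F(\cM,n,D)\le1/D$ for all $n$ \citep{Rains}. For antidegradable channels, the bounds of \citet{MW} and \citet{KDWW} quoted above are independent of $n$, but they do not force the fidelity below $1/2$. \citet{Kondra} proved an exponential strong converse for degradable and antidegradable channels, and \citet{CT} and \citet{BT} proved one for all channels. Those theorems concern codes whose rate exceeds the capacity. They also apply to the channels of Proposition~\ref{prop:log}, for which \eqref{eq:question} is false, so no theorem of that generality can yield \eqref{eq:question}. The closest recent work is that of \citet{CAS}. They ask how well quantum information can be preserved by zero-capacity channels, and they determine the optimal asymptotic fidelity of erasure channels.

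Several ideas in our proof have precedents. \citet{ZW} and \citet{Hirche} show that the private capacity vanishes when the environment has suitable unbiased estimators of the receiver's observables. We need a weak statement in the opposite direction, Lemma~\ref{lem:est}, which we prove as a tool and for which we claim no priority. Its proof combines the less noisy order of \citet{Watanabe} with the argument behind the uncertainty principle of \citet{Hardy}. It is related to the finding of \citet{Hayashi02} that large deviation bounds which are uniform in the parameter are governed by the symmetric logarithmic derivative. Comparing two operator orderings through one generating polynomial is in the spirit of the quantum MacWilliams identities \citep{SL}. The proof of Theorem~\ref{thm:private} adapts the superactivation argument of \citet{SY}, in which the purifying system of a private code is sent through a second channel.

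\subsection{Notation}

We write $d=\dim A$ and assume $d\ge2$. The operators on a space $H$ form $\cL(H)$, and $\cM^*$ is the adjoint of $\cM$, a unital completely positive map. We take $E$ minimal, so that $\cM^c(I)$ is positive definite. For $s\in(0,1)$ let
\[
\cW_s(\rho)=(1-s)\rho+s\tr(\rho)I/d,\qquad \cM_s=\cM\circ\cW_s .
\]
For a state $\alpha$ and a positive operator $\tau$, the relative entropy is $S(\alpha\|\tau)=\tr\alpha(\ln\alpha-\ln\tau)$. Conditional entropies $H(\cdot|\cdot)$ and the binary entropy $h$ are measured in bits.

We use the standard capacity formulas \citep{Devetak,CWY}. The capacity $Q(\cM)$ is the supremum of $-H(C|B^{\ox n})/n$ over $n$ and over pure input states on $C\ox A^{\ox n}$. Also, $P(\cM)=0$ if and only if, for every $n$ and every finite ensemble of states on $A^{\ox n}$, the Holevo informations of the receiver and the environment satisfy $\chi_B\le\chi_E$.

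\subsection{Organization of the Paper}

Section~\ref{sec:upper} states the upper bounds on the fidelity and applies them to examples. Section~\ref{sec:lower} gives the lower bounds. Sections~\ref{sec:proof1} and~\ref{sec:proof2} prove the two theorems from which the main result follows. Two lemmas are proved in Appendix~\ref{sec:app}.

\section{Upper Bounds}\label{sec:upper}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $Q(\cM)=0$ and $s\in(0,1)$. Let $\omega$ be a state on $B$ whose support contains that of $\cM(I)$, for instance the maximally mixed state, and put
\[
\cN(\rho)=(1-s)\cM(\rho)+s\tr(\rho)\,\omega .
\]
There are $C,\theta>0$ such that $F(\cN,n,D)\le CD^{-\theta}$ for all $n$ and $D$. In particular,
\[
k_\varepsilon(\cN,n)\le\frac1\theta\log_2\frac C{1-\varepsilon}\qquad\text{for all $n$ and all }\varepsilon\in(0,1).
\]
\end{theorem}

The argument depends on whether $\cM$ can carry private classical information. The next two theorems treat the two cases.

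\begin{theorem}\label{thm:explicit}
If $P(\cM)=0$, then for all $s\in(0,1)$ and all $n$ and $D$,
\[
F(\cM_s,n,D)\le 2^{1/4}\,D^{-s/(8\ln 2d)} .
\]
\end{theorem}

We outline the argument here and give the details in Section~\ref{sec:proof1}.

\begin{proof}[Proof Sketch]
\textbf{Step 1. Copying a decoder operator to the environment.} The fidelity is controlled by the operators $Y=\cR^*(|j\ra\la i|)$. When $|i\ra$ is sent, the expectation of $YY^*$ is at most $1/D$ on average over $j$. Since $P(\cM)=0$, the environment has an operator $X$ with bounded second moments and with the same expectation as $Y$ on every input.

\textbf{Step 2. Bounding one polynomial in two ways.} We interpolate, at each channel use, between multiplying $X^*$ and $Y$ at the output and multiplying their images at the input. This gives a polynomial $G(z)$. At $z=1$ the two factors commute, so the Cauchy--Schwarz inequality applies in either order. With noise, one order bounds $G$ on a disc that contains $0$ and $1$, and the other makes it small on a disc around $1$. Neither disc depends on $n$.

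\textbf{Step 3. Passing from $z=1$ to $z=0$.} The three-circles theorem shows that $G(0)$ is small, and $G(0)$ bounds the fidelity.
\end{proof}

\begin{theorem}\label{thm:private}
If $Q(\cM)=0$ and $P(\cM)>0$, then there are $C,\theta>0$ such that $F(\cM,n,D)\le CD^{-\theta}$ for all $n$ and $D$.
\end{theorem}

No added noise is needed in this case. The proof is in Section~\ref{sec:proof2}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\lambda\in(0,1]$ with $\omega\ge\lambda\cM(I/d)$. Put $t=\lambda s/2$, and define $u\in(0,1)$ by $(1-u)(1-t)=1-s$. The operator $s\omega-(1-u)t\cM(I/d)$ is positive and has trace $u$, so it equals $u\omega'$ for a state $\omega'$. Then
\[
\cN(\rho)=(1-u)\cM_t(\rho)+u\tr(\rho)\,\omega' ,
\]
so $\cN$ is $\cM_t$ followed by a channel. Absorbing this channel into the decoder, and then $\cW_t$ into the encoder, gives
\[
F(\cN,n,D)\le F(\cM_t,n,D)\le F(\cM,n,D).
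\]
Apply Theorem~\ref{thm:explicit} to the middle term if $P(\cM)=0$, and Theorem~\ref{thm:private} to the last term otherwise.
\end{proof}

\begin{remark}
The bounds extend to entanglement generation, with or without free forward classical communication, at the price of a square root \citep[compare][]{BKN}. By conditioning on the classical message and by linearity, it suffices to consider a pure input $\sum_i\sqrt{p_i}\,|i\ra\ox e_i$ in Schmidt form. A change of basis on the reference can be compensated in the decoder. Let $A_k$ be Kraus operators of $\cR\circ\cN^{\ox n}$, and let $\Gamma$ be the Gram matrix of the vectors $(\la i|A_ke_i\ra)_k$. Then $\Gamma_{ii}\le1$, and the generation fidelity $F_g$ is at most $\mu/D$, where $\mu$ is the top eigenvalue of $\Gamma$. A unit top eigenvector $v$ has $\mu|v_i|^2\le1$, so $\sum_i|v_i|\ge\sqrt\mu$. If $\zeta_i$ is the phase of $v_i$, an encoder with the Kraus operator $\sum_i\zeta_i|e_i\ra\la i|$ has fidelity at least $\zeta^*\Gamma\zeta/D^2\ge\mu^2/D^2\ge F_g^2$.
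\end{remark}

For fixed $A$ and $B$, the channels form a convex body in a real affine space. We equip that space with Lebesgue measure.

\begin{corollary}\label{cor:dichotomy}
For almost every channel $\cN$ from $A$ to $B$, either $k_\varepsilon(\cN,n)=\Theta(n)$ for every $\varepsilon\in(0,1)$, or $k_\varepsilon(\cN,n)=O(1)$ for every $\varepsilon\in(0,1)$. The second alternative holds at every interior point of the set $Z=\{\cN:Q(\cN)=0\}$.
\end{corollary}

\begin{proof}
The Kraus operators of $\Lambda$ can be taken of rank at most $d^n$, which gives $F(\cN,n,D)\le d^n/D$. So the first alternative holds whenever $Q(\cN)>0$.

The set $Z$ is closed, since $Q$ is a supremum of continuous functions. Let $Z_s$ be its image under $\cM\mapsto(1-s)\cM+s\tr(\cdot)I/\dim B$. Then $Z_s\subseteq Z$ by data processing, and $\operatorname{vol}(Z_s)\to\operatorname{vol}(Z)$ as $s\to0$. Hence $\bigcup_sZ_s$ contains almost every point of $Z$. It also contains every interior point. Theorem~\ref{thm:main} applies on this union.
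\end{proof}

\subsection{Examples}

\begin{example}[Depolarizing channel]
Let $p_*=\min\{p:Q(\cD_p)=0\}$. For every $\varepsilon\in(0,1)$, we have $k_\varepsilon(\cD_p,n)=\Theta(n)$ if $p<p_*$ and $k_\varepsilon(\cD_p,n)=O(1)$ if $p>p_*$. For $1/4<p<3/4$ and every $n$,
\[
F(\cD_p,n,D)\le2^{1/4}D^{-(4p-1)/23},\qquad
k_\varepsilon(\cD_p,n)\le\frac{23}{4p-1}\Big(\frac14+\log_2\frac1{1-\varepsilon}\Big).
\]
\end{example}

\begin{proof}
For $p'<p$ we have $\cD_p=\cD_{p'}\circ\cW_s$ with $1-s=(3-4p)/(3-4p')$. Take $p'=p_*$ and apply Theorem~\ref{thm:main}; the value of $p_*$ is not needed. The channel $\cD_{1/4}$ is antidegradable \citep{Bruss}. With $p'=1/4$ we get $s=(4p-1)/2$, and Theorem~\ref{thm:explicit} gives the explicit bounds because $16\ln4<23$.
\end{proof}

\begin{example}[Thermal damping]\label{ex:thermal}
The conclusion of Theorem~\ref{thm:main} holds for $\mathcal G\circ\cM$ whenever $Q(\cM)=0$ and $\mathcal G$ has a positive definite Choi matrix. In particular, it holds for the generalized amplitude damping channel with damping probability $\gamma\in(1/2,1)$ and excited-state population in $(0,1)$.
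\end{example}

\begin{proof}
For small $s$, the channel $\mathcal G$ is a mixture of a channel $\mathcal G'$, with weight $1-s$, and the channel that outputs the maximally mixed state. Apply Theorem~\ref{thm:main} to $\mathcal G'\circ\cM$. At a fixed population, damping by $\gamma$ is damping by $1/2$ followed by damping by $2\gamma-1$. The first factor is antidegradable \citep{KSW}, and the second has four linearly independent Kraus operators.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We first record that the familiar single-excitation encoding violates \eqref{eq:question} for two zero-capacity channels.

\begin{proposition}\label{prop:log}
Let $\gamma\in[1/2,1)$. For all $n$, the qubit amplitude damping channel with damping probability $\gamma$ has $F(\cM,n,n)\ge1-\gamma$, and the qubit erasure channel with erasure probability $\gamma$ has $F(\cM,n,n)\ge(1-\gamma)^2$.
\end{proposition}

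\begin{proof}
Encode $|i\ra$ as the state in which only qubit $i$ is excited, and let the decoder invert this map on its range. Under amplitude damping, the Kraus operator with no decay acts on the code as $\sqrt{1-\gamma}$ times the identity. Under erasure, first replace each erased qubit by $|0\ra$. If $m$ qubits survive, one Kraus operator of the coded channel is a projection of rank $m$. So the fidelity is at least $\mathbb E(m/n)^2\ge(1-\gamma)^2$.
\end{proof}

Both channels are antidegradable, yet $k_\varepsilon\ge\log_2n$ for $\varepsilon$ close to $1$. Thus the noise in Theorem~\ref{thm:main} cannot be omitted, and Example~\ref{ex:thermal} fails at zero temperature. The support condition on $\omega$ is also needed, because erasure with probability $\gamma>1/2$ is a mixture of erasure with probability $1/2$ and a constant channel.

Next we show that the exponent in Theorem~\ref{thm:explicit} cannot be improved by more than a factor $O(\log(1/s))$ as $s\to0$.

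\begin{proposition}
Let $\cM$ be the qubit erasure channel with erasure probability $1/2$. Let $t=O(s\log(1/s))$ be the entropy in bits of $(1-3s/4,s/4,s/4,s/4)$, and suppose that $t<1/2$. There are arbitrarily large $D$ with
\[
\sup_nF(\cM_s,n,D)\ge\tfrac14D^{-12t}.
\]
\end{proposition}

\begin{proof}
Lower the erasure probability in $\cM_s$ to $1/2-t$. At the maximally mixed input, the new channel has coherent information $(1/2+t)(1-t)-(1/2-t)\ge t$. For large $n$ it therefore has a code with $D=\lceil2^{nt/2}\rceil$ and fidelity at least $1/2$.

Use the same code on $\cM_s$. Let $f\in[0,1]$ be its fidelity given the erasure pattern, and let $\ell$ be the likelihood ratio of the modified law of the pattern to the uniform law. Under the uniform law, $\mathbb E\ell f\ge1/2$ and $\mathbb E\ell^2=(1+4t^2)^n$. By the Cauchy--Schwarz inequality,
\[
\mathbb Ef\ge\mathbb Ef^2\ge\tfrac14e^{-4t^2n}\ge\tfrac14D^{-12t}.\qedhere
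\]
\end{proof}

\section{Proof of Theorem~\ref{thm:explicit}}\label{sec:proof1}

The first lemma provides the environment's estimator.

\begin{lemma}\label{lem:est}
Let $P(\cM)=0$, let $\rho$ be a positive definite state on $A$, and let $Y\in\cL(B)$. There is $X\in\cL(E)$ such that $(\cM^c)^*(X)=\cM^*(Y)$ and
\[
\tr[\cM^c(\rho)(X^*X+XX^*)]\le\tr[\cM(\rho)(Y^*Y+YY^*)].
\]
\end{lemma}

If $\cM=\mathcal G\circ\cM^c$ is antidegradable, one can simply take $X=\mathcal G^*(Y)$, by the Kadison--Schwarz inequality. The general case is proved in Appendix~\ref{app:est}.

Define the unital completely positive maps
\[
\cB=(\cM\circ\cW_s)^*,\qquad \cE=(\cM^c\circ\cW_s)^*,
\]
and write $\cB_n,\cE_n$ for their $n$th tensor powers. Put $r=1-s$. For $X\in\cL(E)$ and $Y\in\cL(B)$, abbreviate $\widetilde X=(\cM^c)^*(X)$ and $\widetilde Y=\cM^*(Y)$. For $z\in\mathbb C$ let
\begin{equation}\label{eq:kernel}
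K_z(X,Y)=\cE(X)\cB(Y)+zr^2\big[V^*(Y\ox X)V-\widetilde X\widetilde Y\big]\in\cL(A).
\end{equation}
This map is bilinear. Its tensor power $K_z^{\ox n}$ is the bilinear map on $\cL(E^{\ox n})\times\cL(B^{\ox n})$ that sends $(\bigotimes_iX_i,\bigotimes_iY_i)$ to $\bigotimes_iK_z(X_i,Y_i)$. The next lemma holds for every channel $\cM$ and is proved in Appendix~\ref{app:kernel}.

\begin{lemma}\label{lem:kernel}
Let $\rho$ be a state on $A^{\ox n}$, let $X\in\cL(E^{\ox n})$ and $Y\in\cL(B^{\ox n})$, and define the polynomial $G(z)=\tr[\rho\,K_z^{\ox n}(X^*,Y)]$.
\begin{enumerate}
\item[(i)] If $r|z|\le1$, then $|G(z)|^2\le\tr[\rho\,\cE_n(X^*X)]\,\tr[\rho\,\cB_n(Y^*Y)]$.
\item[(ii)] If $r|z|\le1$ and $2(d^2-1)r^2|1-z|\le s$, then $|G(z)|^2\le\tr[\rho\,\cE_n(XX^*)]\,\tr[\rho\,\cB_n(YY^*)]$.
\end{enumerate}
\end{lemma}

Let $\vartheta=s/\ln(4d^2)\in(0,1)$. We claim that every state $\rho$ on $A^{\ox n}$ and every $Y\in\cL(B^{\ox n})$ with $\|Y\|\le1$ satisfy
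\begin{equation}\label{eq:key}
\tr[\rho\,\cB_n(Y)^*\cB_n(Y)]\le\sqrt2\,\big(\tr[\rho\,\cB_n(YY^*)]\big)^{\vartheta/2}.
\end{equation}

To prove this, note that $P(\cM^{\ox n})=0$ and that $\cW_s^{\ox n}(\rho)$ is positive definite. Lemma~\ref{lem:est}, applied to this channel and this state, gives $X$ with
\[
\cE_n(X)=\cB_n(Y),\qquad \tr[\rho\,\cE_n(X^*X+XX^*)]\le2 .
\]
For this $X$, the left side of \eqref{eq:key} equals $G(0)$. Write $a=\tr[\rho\,\cB_n(YY^*)]$ and change variables by
\[
z(w)=\frac{w+r}{r(1+rw)},\qquad\text{so that}\qquad z(-r)=0,\qquad z(w)-1=\frac{(1-r^2)w}{r(1+rw)} .
\]
The map $w\mapsto rz(w)$ preserves the closed unit disc. Hence Lemma~\ref{lem:kernel}(i) gives $|G(z(w))|\le\sqrt2$ for $|w|\le1$. For $|w|\le w_0:=1/(4d^2)$, we use $1-r^2\le2s$ to get
\[
2(d^2-1)r^2|1-z(w)|\le\frac{4(d^2-1)s\,w_0}{1-w_0}\le s .
\]
So Lemma~\ref{lem:kernel}(ii) gives $|G(z(w))|\le\sqrt{2a}$ for $|w|\le w_0$. By Hadamard's three-circles theorem and the maximum principle,
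\[
|G(z(w))|\le(\sqrt{2a})^{\vartheta}(\sqrt2)^{1-\vartheta}\qquad\text{for }|w|\le w_0^{\vartheta}=e^{-s}.
\]
Since $r\le e^{-s}$, we may take $w=-r$. This proves \eqref{eq:key}.

Now fix a code $(\cT,\cR)$ for $\cM_s^{\ox n}$, with coded channel $\Lambda$. Put
\[
\rho_i=\cT(|i\ra\la i|),\qquad Y_{ij}=\cR^*(|j\ra\la i|),\qquad a_{ij}=\la j|\Lambda(|i\ra\la i|)|j\ra .
\]
Then $\sum_ja_{ij}=1$. The Kadison--Schwarz inequality gives $Y_{ij}Y_{ij}^*\le\cR^*(|j\ra\la j|)$. Hence $\|Y_{ij}\|\le1$ and $\tr[\rho_i\cB_n(Y_{ij}Y_{ij}^*)]\le a_{ij}$.

Let $T_k$ be Kraus operators of $\cT$, so that $\sum_k\|T_k|j\ra\|^2=1$. By the Cauchy--Schwarz inequality and \eqref{eq:key},
\[
\big|\la i|\Lambda(|i\ra\la j|)|j\ra\big|
=\Big|\sum_k\la j|T_k^*\cB_n(Y_{ij})T_k|i\ra\Big|
\le\big(\tr[\rho_i\cB_n(Y_{ij})^*\cB_n(Y_{ij})]\big)^{1/2}
\le2^{1/4}a_{ij}^{\vartheta/4}.
\]
The average of $a_{ij}$ over all pairs $(i,j)$ is $1/D$. Substituting into \eqref{eq:F} and using Jensen's inequality gives $F\le2^{1/4}D^{-\vartheta/4}$. Since $\vartheta/4=s/(8\ln2d)$, the theorem follows.\qed

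\section{Proof of Theorem~\ref{thm:private}}\label{sec:proof2}

We show that a code of large fidelity could be used to make a private bit coherent, which would contradict $Q(\cM)=0$.

\medskip
\noindent\textbf{A private bit with exponentially small error.}
Since $P(\cM)>0$, some finite ensemble on some $A^{\ox m_0}$ has $\chi_B>\chi_E$. Fix a rate $R$ strictly between these values. Draw two codebooks of $\lceil2^{mR}\rceil$ words of length $m$, with all letters drawn independently from the ensemble. We use two standard random coding bounds.
\begin{itemize}
\item Since $R<\chi_B$, the receiver can decode the union of the codebooks with an expected average error that is exponentially small in $m$ \citep{Hayashi07}.
\item Since $R>\chi_E$, the environment's state averaged over either codebook is, in expected trace distance, exponentially close to its mean \citep{Hayashi15,CG}.
\end{itemize}
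Take the uniform mixtures over a good pair of codebooks, and pad with a fixed state. We obtain $c>0$ such that, for every large $N$, there are states $\alpha_0,\alpha_1$ on $A^{\ox N}$ with
\begin{equation}\label{eq:bit}
\tfrac12\|\cM^{\ox N}(\alpha_0-\alpha_1)\|_1\ge1-\eta,\qquad
\tfrac12\|(\cM^c)^{\ox N}(\alpha_0-\alpha_1)\|_1\le\eta,
\end{equation}
where $\eta=e^{-cN}\le1/25$.

Let $\psi_0,\psi_1\in A^{\ox N}\ox A'$ purify these states, with $\dim A'=d^N$, and put $\Psi_i=V^{\ox N}\psi_i$. The first inequality in \eqref{eq:bit} gives a projection $\Pi$ on $B^{\ox N}$ with
\[
\|(I-\Pi)\Psi_0\|^2+\|\Pi\Psi_1\|^2\le\eta .
\]
The second, with the Fuchs--van de Graaf inequality and Uhlmann's theorem, gives a unitary $U$ on $B^{\ox N}\ox A'$ with $\la\Psi_1,U\Psi_0\ra\ge1-\eta$. The operator $O=(I-\Pi)U\Pi+\Pi U^*(I-\Pi)$ is Hermitian, has norm at most one, and satisfies
\begin{equation}\label{eq:O}
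\operatorname{Re}\la\Psi_1,O\Psi_0\ra\ge1-2\eta-2\sqrt\eta\ge\tfrac12 .
\end{equation}

\medskip
\noindent\textbf{Sending the purifying system through the code.}
Let $\Lambda$ be the coded channel of any code for $\cM^{\ox n}$ with dimension $D\ge d^N$ and fidelity $F$. We may assume $F\ge D^{-2}$. Embed $A'$ in $\mathbb C^D$ and extend $O$ by zero. For a unitary $W$ on $\mathbb C^D$ let $\Lambda_W(\cdot)=W^*\Lambda(W\cdot W^*)W$. Its Haar average is
\begin{equation}\label{eq:twirl}
\mathbb E\Lambda_W=f\,\mathrm{id}+(1-f)\tr(\cdot)\frac ID,\qquad f=\frac{D^2F-1}{D^2-1}\in[F-D^{-2},1].
\end{equation}

Prepare $(|0\ra\ox\psi_0+|1\ra\ox\psi_1)/\sqrt2$ and call the first qubit $C$. Send $A^{\ox N}$ through $\cM^{\ox N}$, and send $A'$ through $\Lambda_W$. Call the two outputs together $B'$, and let $b(W)$ be the expectation of $\sigma_x\ox O$ in the resulting state on $C\ox B'$. The identity term of \eqref{eq:twirl} contributes at least $f/2$ to the average of $b(W)$, by \eqref{eq:O}. The other term contributes at most $d^N/D$ in absolute value, because $O$ is supported on $B^{\ox N}\ox A'$. Thus
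\begin{equation}\label{eq:blower}
\mathbb E\,b(W)\ge f/2-d^N/D .
\end{equation}

For fixed $W$, the state on $C\ox B'$ is produced by $N+n$ uses of $\cM$ followed by a decoder. Since $Q(\cM)=0$, concavity of conditional entropy and data processing give $H(C|B')\ge0$. Let $\mathsf Z$ and $\mathsf X$ be the outcomes of measuring $\sigma_z$ and $\sigma_x$ on $C$. The uncertainty relation of \citet{Berta} states that
\[
H(\mathsf Z|B')+H(\mathsf X|B')\ge1+H(C|B'),
\]
and the right side is at least $1$. The projection $\Pi$ guesses $\mathsf Z$ with error at most $\eta/2$. The measurement $(I\pm O)/2$ guesses $\mathsf X$ with error $(1-b(W))/2$. By Fano's inequality,
\[
1\le h(\eta/2)+h\Big(\frac{1-b(W)}2\Big)\le2\sqrt\eta+1-\frac{b(W)^2}2 .
\]
So $b(W)\le2\eta^{1/4}$ for every $W$. Together with \eqref{eq:twirl} and \eqref{eq:blower}, this gives
\[
F\le D^{-2}+2d^N/D+4e^{-cN/4}.
\]
For large $D$, choose $N=\lfloor\ln D/(2\ln d)\rfloor$. Then $F\le3D^{-1/2}+4e^{c/4}D^{-c/(8\ln d)}$ for every $n$. The finitely many remaining values of $D$ are covered by enlarging the constant.\qed

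\section{Discussion}

We have shown that a generic channel of zero quantum capacity carries only a bounded number of qubits at any fixed nonzero fidelity, however often it is used. Intermediate growth, as for amplitude damping, is confined to a null subset of the boundary of the zero-capacity set.

Two questions remain open. First, we do not classify the boundary channels. Theorem~\ref{thm:private} covers those of positive private capacity, and Proposition~\ref{prop:log} shows that some others violate \eqref{eq:question}. We do not know the answer for the depolarizing channel at the single point $p=p_*$. Second, we do not determine the best exponent for a given channel. In particular, the exponent in Theorem~\ref{thm:private} depends on a private code and is not explicit.

\appendix
\section{Proofs}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:kernel}}\label{app:kernel}

\textbf{Two seminorms.}
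For $u=\sum_kY_k\ox\psi_k\in\cL(B)\ox A$, define
\[
\|u\|_{\cB}^2=\sum_{k,l}\la\psi_k,\cB(Y_k^*Y_l)\psi_l\ra,\qquad
m(u)=\sum_k\cB(Y_k)\psi_k,\qquad
\widehat u=\sum_k(Y_k\ox I)V\psi_k .
\]
By complete positivity, $\|\cdot\|_{\cB}$ comes from a positive semidefinite inner product. Let $U_0=I,U_1,\dots,U_{d^2-1}$ be unitaries on $A$ with $\tr(U_a^*U_b)=d\,\delta_{ab}$, for instance the Weyl operators. Expand $\sum_k\widetilde Y_k\ox\psi_k=\sum_aU_a\ox u_a$, and put
\[
p(u)=\|(I-VV^*)\widehat u\|,\qquad q(u)^2=\sum_{a\ge1}\|u_a\|^2 .
\]
We claim that
\begin{equation}\label{eq:split}
\|u\|_{\cB}^2\ge\|m(u)\|^2+r\,p(u)^2+s\,q(u)^2 .
\end{equation}
We may take the $\psi_k$ orthonormal. Since $\cB(Y)=r\widetilde Y+s\tr(\widetilde Y)I/d$, the Kadison--Schwarz inequality gives
\[
\|u\|_{\cB}^2=r\|\widehat u\|^2+\frac sd\sum_k\tr\cM^*(Y_k^*Y_k)
\ge r\|\widehat u\|^2+\frac sd\sum_k\tr\widetilde Y_k^*\widetilde Y_k .
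\]
The right side equals $r[\|V^*\widehat u\|^2+p(u)^2]+s[\|u_0\|^2+q(u)^2]$. Now $m(u)=rV^*\widehat u+su_0$, so \eqref{eq:split} follows from convexity of the squared norm.

For $v=\sum_kX_k\ox\varphi_k\in\cL(E)\ox A$, define $\|v\|_{\cE}$, $m(v)$, $\widehat v$, $v_a$, $p(v)$ and $q(v)$ in the same way, using $\cE$ and $I\ox X_k$. The analogue of \eqref{eq:split} holds by the same proof.

\medskip
\noindent\textbf{One channel use.}
Define sesquilinear forms, antilinear in the first argument, by
\[
\beta_z(X\ox\varphi,Y\ox\psi)=\la\varphi,K_z(X^*,Y)\psi\ra,\qquad
\beta'_z(Y\ox\psi,X\ox\varphi)=\la\psi,K_z(X,Y^*)\varphi\ra .
\]
From \eqref{eq:kernel},
\[
\beta_z(v,u)=\la m(v),m(u)\ra+zr^2\la\widehat v,(I-VV^*)\widehat u\ra .
\]
If $r|z|\le1$, its modulus is at most $\|m(v)\|\|m(u)\|+rp(v)p(u)$. By \eqref{eq:split} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:c1}
|\beta_z(v,u)|\le\|v\|_{\cE}\|u\|_{\cB}.
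\end{equation}

For the other ordering, note that $[\cE(X),\cB(Y)]=r^2[\widetilde X,\widetilde Y]$. Hence \eqref{eq:kernel} can be rewritten as
\[
K_z(X,Y)=\cB(Y)\cE(X)+zr^2\big[V^*(Y\ox X)V-\widetilde Y\widetilde X\big]+(1-z)r^2[\widetilde X,\widetilde Y].
\]
It follows that
\[
\beta'_z(u,v)=\la m(u),m(v)\ra+zr^2\la\widehat u,(I-VV^*)\widehat v\ra
+(1-z)r^2\sum_{a,b\ge1}\la u_a,[U_b,U_a^*]v_b\ra .
\]
The terms with $a=0$ or $b=0$ vanish because $U_0=I$. Each commutator has norm at most $2$, so the double sum is at most $2(d^2-1)q(u)q(v)$ in modulus. Under the hypotheses of (ii), \eqref{eq:split} therefore gives
\begin{equation}\label{eq:c2}
|\beta'_z(u,v)|\le\|m(u)\|\|m(v)\|+rp(u)p(v)+sq(u)q(v)\le\|u\|_{\cB}\|v\|_{\cE}.
\end{equation}

\medskip
\noindent\textbf{Tensor powers.}
After quotienting by null vectors, \eqref{eq:c1} and \eqref{eq:c2} say that the two forms are represented by contractions between Hilbert spaces. A tensor power of a contraction is a contraction. The tensor powers of the two inner products are those defined by $\cB_n$ and $\cE_n$, and the tensor powers of the two forms are those defined by $K_z^{\ox n}$. So \eqref{eq:c1} and \eqref{eq:c2} hold for $n$ uses, under the same conditions on $z$.

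For $\psi\in A^{\ox n}$,
\[
\la\psi,K_z^{\ox n}(X^*,Y)\psi\ra=\beta_z^{\ox n}(X\ox\psi,Y\ox\psi)=(\beta_z')^{\ox n}(Y^*\ox\psi,X^*\ox\psi).
\]
The first expression gives (i), and the second gives (ii), for $\rho=|\psi\ra\la\psi|$. For a general $\rho$, sum over a spectral decomposition and apply the Cauchy--Schwarz inequality.\qed

\subsection{Proof of Lemma~\ref{lem:est}}\label{app:est}

We need the following form of Hardy's uncertainty principle.

\begin{lemma}\label{lem:hardy}
Let $\gamma>J\ge0$. Let $g$ be an entire function with $|g(x+iy)|\le e^{Jy^2/4}$ for all real $x,y$, and with $\int_{\mathbb R}|g(x)|^2e^{\gamma x^2/2}dx\le1$. Then $g\equiv0$.
\end{lemma}

\begin{proof}
For $t>0$ let $g_t(z)=t^{-1}\int_0^tg(z+x)\,dx$ and $\phi(z)=e^{Jz^2/4}g_t(z)$. Then $|\phi(x+iy)|\le e^{Jx^2/4}$. For $x\ge0$, the Cauchy--Schwarz inequality gives $|\phi(x)|\le t^{-1/2}e^{-(\gamma-J)x^2/4}$.

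Consider $f(w)=e^{iJw/4}\phi(\sqrt w)$ on the closed upper half-plane. It is continuous there, holomorphic inside, and of at most exponential growth. It is bounded on the real axis and on the positive imaginary axis. By the Phragm\'en--Lindel\"of principle in each quadrant, $f$ is bounded.

A bounded holomorphic function on the half-plane that is not identically zero satisfies $\int_{\mathbb R}\ln|f(w)|(1+w^2)^{-1}dw>-\infty$ \citep{Koosis}. But $\ln|f(w)|\le-\frac12\ln t-(\gamma-J)w/4$ for $w>0$, so this integral diverges. Hence $g_t\equiv0$. Letting $t\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:est}]
Write $Y=Y_1+iY_2$ with $Y_1,Y_2$ Hermitian. Then $Y^*Y+YY^*=2(Y_1^2+Y_2^2)$, so it suffices to find a Hermitian $X$ for each Hermitian $Y$. By subtracting a multiple of the identity, and adding it back to $X$ at the end, we may assume that $\tr[\cM(\rho)Y]=0$. Put $v=\tr[\cM(\rho)Y^2]$ and $\sigma=\cM^c(\rho)$. The state $\sigma$ is positive definite.

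Give the Hermitian operators on $E$ the real inner product $\operatorname{Re}\tr(\sigma XX')$. For a traceless Hermitian $\delta$ on $A$, let $L_\delta$ be the Hermitian solution of
\[
\tfrac12(\sigma L_\delta+L_\delta\sigma)=\cM^c(\delta).
\]
The inner product of $X$ with $L_\delta$ is $\tr[X\cM^c(\delta)]$. In particular, $\tr(\sigma L_\delta)=0$. We will prove that
\begin{equation}\label{eq:fisher}
\big(\tr[Y\cM(\delta)]\big)^2\le v\tr(\sigma L_\delta^2)\qquad\text{for every such }\delta .
\end{equation}

Assume \eqref{eq:fisher} for the moment. Then $L_\delta\mapsto\tr[Y\cM(\delta)]$ is a well-defined functional of norm at most $\sqrt v$ on the linear space of all $L_\delta$. Let $X$ be the element of that space that represents it. Then $\tr(\sigma X^2)\le v$, and $\tr[X\cM^c(\delta)]=\tr[Y\cM(\delta)]$ for all traceless Hermitian $\delta$. The same equality holds for $\delta=\rho$, where both sides vanish. Thus $(\cM^c)^*(X)=\cM^*(Y)$, as required.

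Suppose now that \eqref{eq:fisher} fails. Rescale $\delta$ so that $\tr[Y\cM(\delta)]=1$, and put $J=\tr(\sigma L_\delta^2)$. Then $vJ<1$. Choose $\gamma>J$ with $\gamma v<1$, and then $\kappa>0$ with $\kappa/(1+2\kappa v)>\gamma/2$. We derive a contradiction in three steps.

\medskip
\noindent\textbf{Step 1. A relative entropy bound for the receiver.}
Let $\rho_t=\rho+t\delta$, which is a state for small real $t$. Given $\ell>0$, for all large $m$ define the positive definite operator
\[
\tau=\rho^{\ox m}+\int_{-\ell}^{\ell}e^{\gamma x^2/2}\,\rho_{x/\sqrt m}^{\ox m}\,dx .
\]
Put $\tau_B=\cM^{\ox m}(\tau)$ and $\tau_E=(\cM^c)^{\ox m}(\tau)$. Let $\overline Y=m^{-1/2}\sum_{i=1}^mY^{(i)}$, where $Y^{(i)}$ is $Y$ acting on the $i$th output. Measure $\overline Y$. Data processing and the variational formula for classical relative entropy give
\[
S(\cM(\rho)^{\ox m}\|\tau_B)\ge-\kappa v-\ln\tr\big(\tau_Be^{-\kappa\overline Y^2}\big).
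\]
On the input $\rho_{x/\sqrt m}^{\ox m}$, the outcome of $\overline Y$ converges in law to $N(x,v)$ as $m\to\infty$. By bounded convergence,
\[
\limsup_{m\to\infty}\tr\big(\tau_Be^{-\kappa\overline Y^2}\big)
\le1+\int_{\mathbb R}\exp\Big(\frac{\gamma x^2}2-\frac{\kappa x^2}{1+2\kappa v}\Big)dx<\infty .
\]
So there is $c>0$, independent of $\ell$, such that $S(\cM(\rho)^{\ox m}\|\tau_B)\ge\ln c$ for all $m\ge m_0(\ell)$.

\medskip
\noindent\textbf{Step 2. A test for the environment.}
Let $\alpha,\beta$ be states such that the support of $\beta$ contains that of $\alpha$. The ensemble that gives them the weights $t$ and $1-t$ has Holevo information
\[
tS(\alpha\|\beta)-S(t\alpha+(1-t)\beta\|\beta)=tS(\alpha\|\beta)+O(t^2)
\]
in natural units. Apply the inequality $\chi_B\le\chi_E$ to the inputs $\rho^{\ox m}$ and $\tau/\tr\tau$, and let $t\to0$. The normalization of $\tau$ shifts both relative entropies equally, so
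\[
S(\sigma^{\ox m}\|\tau_E)\ge S(\cM(\rho)^{\ox m}\|\tau_B)\ge\ln c .
\]

Define $T=\tau_E^{-1/2}\sigma^{\ox m}\tau_E^{-1/2}$. Since $\sigma^{\ox m}\le\tau_E$, we have $0\le T\le I$. The quantity $\ln\tr(T\sigma^{\ox m})$ is the sandwiched R\'enyi divergence of order $2$ of $\sigma^{\ox m}$ from $\tau_E$, which is at least the relative entropy \citep{ML}. Also $\tr(T\tau_E)=1$. Writing $\sigma_z=\sigma+z\cM^c(\delta)$, we obtain
\begin{equation}\label{eq:test}
\tr(T\sigma^{\ox m})\ge c,\qquad
\int_{-\ell}^{\ell}e^{\gamma x^2/2}\tr\big(T\sigma_{x/\sqrt m}^{\ox m}\big)\,dx\le1 .
\end{equation}

\medskip
\noindent\textbf{Step 3. Analytic continuation.}
For complex $z$ near $0$, use the principal square root to define
\[
R_z=\sigma^{-1/2}\big(\sigma^{1/2}\sigma_z\sigma^{1/2}\big)^{1/2}\sigma^{-1/2},\qquad \Phi_z=R_z\sigma^{1/2}.
\]
The function $R_z$ is holomorphic, is Hermitian for real $z$, and satisfies $R_z\sigma R_z=\sigma_z$. So $\Phi_t\Phi_t^*=\sigma_t$ for real $t$, and
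\[
R_z=I+\tfrac12zL_\delta+z^2R'+O(|z|^3)
\]
with $R'$ Hermitian. The identity $\tr(R_t\sigma R_t)=1$ gives $\tr(\sigma R')=-J/8$. In the Hilbert--Schmidt norm, therefore,
\begin{equation}\label{eq:norm}
\|\Phi_z\|_2^2=1+\frac J4|z|^2-\frac J8(z^2+\bar z^2)+O(|z|^3)
=1+\frac J2(\operatorname{Im}z)^2+O(|z|^3).
\end{equation}

For each integer $\ell\ge1$ choose $m\ge\max\{\ell^3,m_0(\ell)\}$, and put
\[
g_\ell(z)=\tr\big[(\Phi_0^{\ox m})^*\,T\,\Phi_{z/\sqrt m}^{\ox m}\big].
\]
These functions are holomorphic on discs that exhaust the plane. By \eqref{eq:norm} and $\|T\|\le1$,
\[
|g_\ell(x+iy)|\le\exp\big(Jy^2/4+o(1)\big)\qquad(\ell\to\infty),
\]
uniformly on compact sets. We have $g_\ell(0)\ge c$ by \eqref{eq:test}. For real $x$, the inequality $T^2\le T$ gives $|g_\ell(x)|^2\le\tr(T\sigma_{x/\sqrt m}^{\ox m})$.

By Montel's theorem, a subsequence converges locally uniformly to an entire function $g$. It satisfies $|g(x+iy)|\le e^{Jy^2/4}$, and \eqref{eq:test} with Fatou's lemma gives $\int_{\mathbb R}|g(x)|^2e^{\gamma x^2/2}dx\le1$. But $g(0)\ge c>0$, contrary to Lemma~\ref{lem:hardy}. This proves \eqref{eq:fisher} and the lemma.
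\end{proof}

\end{document}
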